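# A surgery formula for Kashaev's quantum dilogarithm invariant of links in closed 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kashaev proved that his state sum of cyclic quantum dilogarithms equals an R-matrix invariant for links in $S^3$. We extend this to links in every closed oriented 3-manifold. The state sum is the renormalized Hennings invariant of small quantum $\mathfrak{sl}_2$, with the link coloured by the Steinberg module, times a Gauss sum of the linking matrix. In particular, it computes the $SO(3)$ Witten–Reshetikhin–Turaev invariant of every rational homology sphere up to an $N$-th root of unity.

Throughout, $N\ge3$ is odd and $\omega$ is a primitive $N$-th root of unity. Exponents are read in $\mathbb Z_N$, where $2$ is invertible, and $q=\omega^{-1/2}$. The symbol $\doteq$ means equality up to a power of $\omega$. Manifolds are connected and oriented, and links $L$ are non-empty.

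## 1. Introduction

Kashaev [K1] attached a state sum $\langle L\rangle_M$ to a triangulated link $L$ in a closed 3-manifold $M$, and set $Q(M,L)=\langle L\rangle_M^N$. The main theorem of [K2] says that $Q(S^3,L)$ is the $N$-th power of an R-matrix invariant.

### Previous results

- Murakami and Murakami [MM] identified that R-matrix invariant with the $N$-th coloured Jones polynomial at an $N$-th root of unity.
- Baseilhac and Benedetti [BB1] established topological invariance for all $M$ and added flat bundles; see also Geer, Kashaev and Turaev [GKT]. A detailed proof of the comparison in $S^3$ is in [BB2].
- J. Murakami [Mu] and De Renzi, Geer and Patureau-Mirand [DGP] extended the R-matrix invariant to other manifolds by surgery.
- For mapping tori of punctured surfaces, Garoufalidis and Yu [GY] factored the Baseilhac–Benedetti invariant into a Bonahon–Liu–Wong–Yang invariant and an abelian one.
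- Surgery formulas are known for Kuperberg invariants [CC] and chromatic invariants of spherical categories [BCG]. These do not cover Kashaev's state sum, which comes from a non-unimodular algebra and depends on a link through charges.

To my knowledge, the state sum $Q(M,L)$ has been identified with an R-matrix invariant only for $M=S^3$. See [BBA, §1.1] for a recent account.

### The new result

Let $U$ be small quantum $\mathfrak{sl}_2$ at $q$, and let $V$ be its $N$-dimensional simple module, the Steinberg module. Let $M$ be obtained by surgery on a framed link $\Lambda\subset S^3$ with $\ell$ components and linking matrix $A$. Let $L\subset S^3\setminus\Lambda$.

Orient and frame $L$ arbitrarily, colour it by $V$, and cut one component open. Evaluate the components of $\Lambda$ with the integral of $U$, by Hennings' rule. The result is a scalar $F'(\Lambda,L)$ times $\mathrm{id}_V$ [DGP]. Let $\Delta^U_\pm$ be the Hennings evaluation of the $\pm1$-framed unknot.

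**Theorem.** *For every closed $M$, every $L\subset M$ and every odd $N\geq 3$,*
$$
Q(M,L)=\left(\frac{F'(\Lambda,L)}{(\Delta^U_+)^{\ell}}\cdot
\frac{\sum_{k\in\mathbb Z_N^\ell}\omega^{k^{T}Ak}}{\big(\sum_{k\in\mathbb Z_N}\omega^{k^2}\big)^{\ell}}\right)^{N}.
\tag{1}
$$

The case $\Lambda=\emptyset$ is the theorem of [K2], in the form given by [MM]. We use that case only for the unknot and chains of unknots. Non-trivial flat bundles are not treated here.

For a rational homology sphere $M$, let $\tau^{SO(3)}(M)$ be the Witten–Reshetikhin–Turaev invariant associated with $U$, normalized to be $1$ on $S^3$. Let
$$G(M)=\mathfrak g^{-\sigma_+}\bar{\mathfrak g}^{-\sigma_-}\sum_k\omega^{k^TAk},\qquad \mathfrak g=\sum_{k\in\mathbb Z_N}\omega^{k^2},$$
be the abelian invariant of [MOO]. Here $\sigma_\pm$ count the positive and negative eigenvalues of $A$.

**Corollary.** *If $b_1(M')>0$, then $\langle L\rangle_{M\#M'}=0$ for all $L\subset M$. Otherwise*
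$$\langle L\rangle_{M\#M'}\doteq |H_1(M')|\;G(M')\;\tau^{SO(3)}(M')\;\langle L\rangle_M .$$
*If $O$ is an unknot in a ball of a closed hyperbolic Dehn filling $M$ of the figure-eight knot, and $\omega=e^{4\pi i/N}$, then*
$$\lim_{N\to\infty,\ N\text{ odd}}\frac{4\pi}{N}\log|\langle O\rangle_M|=\mathrm{Vol}(M).$$

### Method

We place a ribbon graph in each face of a triangulation and evaluate the surgery invariant. Skein relations inside a tetrahedron force its tensor to be Kashaev's, so the two invariants agree up to a constant. A rank argument shows that surgery does not change this constant.

The face variables below are Kashaev's ratio coordinates [K3]; compare [Bai]. Skeins ending on defects, and angle structures as framing corrections, appear in [BJ] and [PP].

## 2. The two invariants

### 2.1 The state sum

An *H-triangulation* of $(M,L)$ is a triangulation of $M$ in which $L$ is a subcomplex containing every vertex. We use only simplicial ones. Order the vertices and give them distinct real numbers $z_i$. Let $r_{ij}$ be the real $N$-th root of $z_i-z_j$.

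A *charge* assigns $\chi(t,e)\in\mathbb Z_N$ to each edge $e$ of each tetrahedron $t$, subject to two conditions:

- the three values at each vertex of $t$ add up to $1/2$;
- $\sum_{t\supset e}\chi(t,e)$ is $0$ if $e\subset L$, and $1$ otherwise.

Call the vertices of $t$, in order, $0,1,2,3$. Put $\epsilon(t)=+$ if $0,1,2$ run counterclockwise as seen from $3$, and $\epsilon(t)=-$ otherwise. Let $a=\chi(t,01)$ and $c=\chi(t,12)$. Define the $N$-periodic functions
$$
w^+(n)=\prod_{j=1}^n\frac{r_{01}r_{23}}{r_{02}r_{13}-\omega^jr_{03}r_{12}},\qquad
w^-(n)=\prod_{j=1}^n\frac{r_{02}r_{13}-\omega^{j-1}r_{03}r_{12}}{r_{01}r_{23}} .
$$
For indices $\alpha,\beta,\gamma,\delta\in\mathbb Z_N$ on the faces $012,023,013,123$, the tensor $T^\pm(a,c)$ vanishes unless $\beta=\gamma+\delta$. In that case it equals
$$
\rho^\pm\,\omega^{\pm(\alpha\delta+\alpha^2/2+ac/2)}\,W^\pm(\gamma-\alpha),\qquad W^\pm(n)=\omega^{cn}w^\pm(n\mp a).
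\tag{2}
$$
The non-zero scalars $\rho^\pm$ depend only on $z_0,\dots,z_3$ and are given in [K1]. The state sum is
$$
\langle L\rangle_M=\nu\sum_{\text{indices}}\prod_tT^{\epsilon(t)}(a,c),\qquad
\nu=N^{2-\#\text{vertices}}\prod_{\text{edges }ij\not\subset L}r_{ij}^{1-N}.
$$

The *front* of a face $ijk$, with $i<j<k$, is the side from which $i,j,k$ appear clockwise. A *front face of $t$* is one whose front points out of $t$. These are $012,023$ if $\epsilon=+$, and $013,123$ if $\epsilon=-$. We regard $T^\pm$ as an $N^2\times N^2$ matrix whose row indices belong to the front faces.

We quote two facts.

**(A)** Charges exist, and $Q(M,L)$ depends only on the pair $(M,L)$. Independence of the order, of $z$ and of $\chi$, and invariance under the elementary moves, is the theorem in [K1, §4]. The existence of charges and the sufficiency of the moves are proved in [BB1]; see also [GKT].

**(B)** Let $C_m\subset S^3$ be a linear chain of $m\ge1$ unknots, that is, a connected sum of $m-1$ Hopf links. Then $\langle C_m\rangle_{S^3}\doteq N^{m-1}$. This follows from [K2, Theorem 1] and [MM]; compare [K1, (4.5), (4.6)].

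### 2.2 The surgery invariant

The Hopf algebra $U$ has generators $E,F,K$ with
$$E^N=F^N=0,\quad K^N=1,\quad KE=q^2EK,\quad KF=q^{-2}FK,\quad [E,F]=\frac{K-K^{-1}}{q-q^{-1}}.$$
The element $K$ is grouplike and pivotal. The coproduct sends $E$ to $E\otimes K+1\otimes E$ and $F$ to $F\otimes1+K^{-1}\otimes F$. The R-matrix is
$$R=\frac1N\sum_{i,j\in\mathbb Z_N}q^{-2ij}K^i\otimes K^j\cdot\sum_{n=0}^{N-1}\frac{(q-q^{-1})^n}{[n]!}\,q^{n(n-1)/2}E^n\otimes F^n .$$

Let $\mathcal C$ be the category of finite-dimensional $\mathbb Z_N$-graded $U$-modules, with $U$ preserving degrees. Its braiding $\Psi$ is that of $U$ times $q^{-kl/2}$ on degrees $k,l$. Its twist $\theta$ is that of $U$ times $q^{-k^2/2}$.

Thus $\mathcal C$ is the module category of a factorizable ribbon Hopf algebra $H=U\otimes\mathbb C[\mathbb Z_N]$ of dimension $N^4$. Let $J$ be the trivial $U$-module in degree $1$. Place the simple projective module $V$ in degree $0$. Diagrams are read upwards, $\Psi$ is the positive crossing, and $\theta$ is the right-handed twist.

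Let $\Delta_\pm$ be the Hennings evaluations of the $\pm1$-framed unknots for $H$.

**Lemma 1.** $\Delta_+=\mathfrak g\,\Delta_+^U\doteq\bar{\mathfrak g}\,\Delta^U_-=\Delta_-$.

*Proof.* The group algebra contributes $\sum_kq^{\mp k^2/2}$, which is $\mathfrak g$ or $\bar{\mathfrak g}$ respectively.

To compute $\Delta^U_\pm$, multiply the two tensor factors of $R^{\pm1}$, with a pivotal element inserted, and apply the integral. The integral extracts the coefficient of one monomial $F^{N-1}E^{N-1}K^s$. So only $n=N-1$ contributes, and $i+j$ is fixed.

Since $N-1$ is even, the top coefficients of $R$ and $R^{-1}$ agree up to a power of $q$. Completing the square in the remaining sum gives $\Delta_\pm^U\doteq C\sum_iq^{\pm2i^2}$, with the same $C\neq0$ for both signs. Hence $\Delta_\pm\doteq C|\mathfrak g|^2$. ∎

As $N$ is odd, we can choose $\mathcal D$ with $\mathcal D^2=\Delta_+\Delta_-$ and $\mathcal D\doteq\Delta_+$. The framing anomaly $\Delta_+/\mathcal D$ is then a power of $\omega$.

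For a $\mathcal C$-coloured ribbon graph $\Gamma\subset M$ with an edge coloured $V$, put
$$\tau(M,\Gamma)=\mathcal D^{-\ell}(\Delta_+/\mathcal D)^{-\mathrm{sign}A}\,F'_{\mathcal C}(\Lambda,\Gamma).$$
Here $F'_{\mathcal C}$ is the Hennings evaluation for $H$ with a $V$-edge cut open. Up to a fixed non-zero factor, $\tau$ is the invariant of [DGP, DGGPR].

For a link coloured by $V$, the group algebra contributes $\sum_kq^{-k^TAk/2}=\sum_k\omega^{k^TAk}$. Therefore (1) is equivalent to
$$\langle L\rangle_M\doteq\tau(M,L).\tag{3}$$

We quote two properties of $\tau$ from [DGGPR].

**(C)** It is a diffeomorphism invariant of $(M,\Gamma)$. It respects the linear skein relations of $\mathcal C$ in any ball, provided a $V$-edge remains outside.

**(D)** It extends to a TQFT. For a torus $\Sigma$ with marked points coloured $W_1,\dots,W_n$, the state space has dimension
$$d=\dim\mathrm{Hom}(\mathcal L\otimes W_1\otimes\dots\otimes W_n,\mathbf 1)$$
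[DGGPR, Theorem 1.1]. Here $\mathcal L$ is the coend, of dimension $\dim H=N^4$, and colours of negative points are dualized.

We use (D) in the following form. Let $P_i$ and $P'_j$ be manifolds bounded by $\Sigma$ and $-\Sigma$. Let $\Gamma_{i,s}\subset P_i$ and $\Gamma'_{j,s'}\subset P'_j$ be graphs ending at the marked points, each with a $V$-edge. Then the matrix
$$\Big(\zeta_{ij}\,\tau(P_i\cup P_j',\ \Gamma_{i,s}\cup\Gamma'_{j,s'})\Big)_{(i,s),(j,s')}$$
has rank at most $d$. The Maslov corrections $\zeta_{ij}$ are powers of the anomaly, hence of $\omega$, and do not depend on the graphs.

## 3. Kashaev's tensor from the quantum plane

Let $X\in\mathcal C$ be the two-dimensional module in degree $1$, with basis $x,y$ and $Kx=qx$, $Fx=y$, $Ey=x$. Then $\theta_X=q$. The braiding fixes $x\otimes x$ and $y\otimes y$, and
$$\Psi(x\otimes y)=q^{-1}y\otimes x,\qquad \Psi(y\otimes x)=q^{-1}x\otimes y+(1-q^{-2})\,y\otimes x.\tag{4}$$

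The tensor algebra of $X$ modulo the image of $\Psi-1$ is the quantum plane $yx=qxy$. The elements $x^N$ and $y^N$ are central, $U$-invariant and of degree $0$. So
$$\mathcal A_z=\mathbb C\langle x,y\rangle/(yx-qxy,\ x^N-1,\ y^N-z)$$
is an $N^2$-dimensional algebra in $\mathcal C$. Its product $m$ and its twist satisfy
$$m\Psi^{\pm1}=m,\qquad \theta=q^{\deg}.\tag{5}$$
Both identities hold because the multiplication maps $X^{\otimes n}\to\mathcal A_z$ are invariant under all braids.

Consider the left $\mathcal A_z$-module $\mathcal M_z=\mathcal A_z\otimes J$. Its degree zero summand is spanned by the monomials $x^iy^{N-1-i}$ and is isomorphic to $V$. On the part coming from degree $k$ of $\mathcal A_z$, its twist is $q^k\cdot q^{-k}\cdot q^{-1/2}$. Thus
$$\theta_{\mathcal M_z}=q^{-1/2}\,\mathrm{id}.\tag{6}$$

Write $\mathcal A_i=\mathcal A_{z_i}$. Let $\mathcal B=\mathcal A_0\otimes\mathcal A_1\otimes\mathcal A_2\otimes\mathcal A_3$ be the braided tensor product algebra. For $i<j$ put
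$$e_{ij}=y_ix_j-q\,x_iy_j.$$
This element is $U$-invariant and has degree $2$.

**Lemma 2.**

1. $e_{ij}e_{kl}=q^2e_{kl}e_{ij}$ if $j\le k$, and $e_{ij}e_{kl}=e_{kl}e_{ij}$ if $k\le i<j\le l$.
2. $e_{ij}^N=z_i-z_j$.
3. $e_{02}e_{13}=e_{01}e_{23}+e_{03}e_{12}$.

*Proof.* Let $s\in\mathcal A_l$ be homogeneous. The braiding of $e_{ij}$ with $s$ is $q^{-\deg s}$ times the flip. By (5) and the definition of the braided product,
$$e_{ij}s=q^{-\deg s}se_{ij}\quad(l\le i),\qquad se_{ij}=q^{-\deg s}e_{ij}s\quad(l\ge j).$$
This gives part 1.

It also gives $e_{ij}^{n+1}=q^{-n}(P+P')(e_{ij}^n)$, where $P(s)=y_isx_j$ and $P'(s)=-qx_isy_j$. Since $PP'=q^2P'P$, we have $(P+P')^N=P^N+P'^N$. Applying this to $1$ gives part 2.

For part 3, expand using (4), writing the four tensor factors in order:
$$
\begin{aligned}
e_{02}e_{13}&=q^{-1}yyxx-q\,yxxy-q\,xyyx+q\,xxyy+(q^2-1)\,xyxy,\\
e_{01}e_{23}&=yxyx-q\,yxxy-q\,xyyx+q^2xyxy,\\
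e_{03}e_{12}&=q^{-1}yyxx-yxyx-xyxy+q\,xxyy.
\end{aligned}
$$
The first line is the sum of the other two. ∎

For a face $f=ijk$, let $\mathcal F_f$ be the algebra generated by
$$u_f=e_{ij}e_{ik}^{-1},\qquad v_f=e_{jk}e_{ik}^{-1}.$$
Its elements are invariant of degree zero, so they are morphisms $\mathbf 1\to\mathcal A_i\otimes\mathcal A_j\otimes\mathcal A_k$. By Lemma 2, $u_fv_f=\omega^{-1}v_fu_f$, and the $N$-th powers of $u_f,v_f$ are $(r_{ij}/r_{ik})^N$ and $(r_{jk}/r_{ik})^N$.

Define $Z|n\rangle=\omega^n|n\rangle$ and $Y|n\rangle=\omega^{n+1/2}|n+1\rangle$ on $\mathbb C^N$. We obtain an isomorphism
$$\pi_f:\mathcal F_f\to\mathrm{End}(\mathbb C^N),\qquad u_f\mapsto\frac{r_{ij}}{r_{ik}}Y^{-1},\quad v_f\mapsto\frac{r_{jk}}{r_{ik}}Z^{-1}.$$

By Lemma 2(1), $\mathcal F_{012}$ commutes with $\mathcal F_{023}$, and $\mathcal F_{013}$ commutes with $\mathcal F_{123}$. Put $\pi'=\pi_{012}\otimes\pi_{023}$ and $\pi''=\pi_{013}\otimes\pi_{123}$. Consider the following four pairs $g''\leftrightarrow g'$:
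$$
\begin{gathered}
u_{013}\leftrightarrow u_{012}u_{023},\qquad v_{013}v_{123}\leftrightarrow v_{023},\qquad v_{013}u_{123}\leftrightarrow v_{012}u_{023},\\
v_{013}\leftrightarrow\omega^{\pm c}u_{012}v_{023}+\omega^{\mp a}v_{012}.
\end{gathered}\tag{7}
$$
For $a=c=0$, Lemma 2 shows that $g''=g'$ in $\mathcal B$ for each pair. The four elements $g''$ generate $\mathcal F_{013}\mathcal F_{123}$. Comparing dimensions, $\mathcal F_{012}\mathcal F_{023}$ and $\mathcal F_{013}\mathcal F_{123}$ are the same matrix algebra $\mathcal F_t\subset\mathcal B$.

**Lemma 3.** *For each pair in (7), with the matching signs,*
$$T^+(a,c)\,\pi''(g'')=\pi'(g')\,T^+(a,c),\qquad \pi''(g'')\,T^-(a,c)=T^-(a,c)\,\pi'(g').$$

*Proof.* In the first three pairs the factors $r_{ij}$ cancel. For $T^+$ the claims become
$$T^+Y_1=Y_1Y_2T^+,\qquad T^+Z_1Z_2=Z_2T^+,\qquad T^+Z_1Y_2=Z_1Y_2T^+.$$
Substituting (2) verifies these for an arbitrary function $W^+$. Taking Hermitian adjoints gives the claims for $T^-$.

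For the last pair, compare entries and put $n=\gamma-\alpha$. The claim becomes
$$(r_{02}r_{13}-\omega^{n\mp a}r_{03}r_{12})\,W^\pm(n)=\omega^{\pm c}\,r_{01}r_{23}\,W^\pm(n\mp1).$$
This is the recursion defining $w^\pm$. ∎

In particular, $T^\pm(0,0)$ intertwines the two irreducible representations $\pi',\pi''$ of $\mathcal F_t$, and so is invertible.

Let $\mathcal G$ be the group generated by $Y$ and $Z$. A *translate* of a tensor is the result of applying an element of $\mathcal G$ to each index. From (2),
$$T^+(a,c)\doteq Y_1^{-a}Z_1^{-c}\,T^+(0,0)\,Z_1^cZ_2^{-a},\qquad T^-(a,c)\doteq Z_1^cZ_2^{-a}\,T^-(0,0)\,Z_1^{-c}Y_1^{-a}.$$
So $T^\pm(a,c)$ is a translate of $T^\pm(0,0)$.

Since $N$ is odd, every element of $\mathcal G$ has order dividing $N$. The same holds for tensor products of such elements, so their eigenvalues are powers of $\omega$. Hence:
$$\text{proportional translates of a non-zero tensor differ by a power of }\omega.\tag{8}$$

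**Lemma 4.** *If $z_1\ne z_2$, then $\mathcal E=\mathcal A_1\otimes\mathcal A_2$ is a free $H$-module.*

*Proof.* Multiplication by $e_{12}$ gives $J^{2}\otimes\mathcal E\cong\mathcal E$. Since $N$ is odd, $J\otimes\mathcal E\cong\mathcal E$. Next consider the morphism
$$X\otimes\mathcal E\to\mathcal E\oplus\mathcal E,\qquad x\otimes s+y\otimes s'\mapsto(x_1s+y_1s',\ x_2s+y_2s').$$
On its kernel, $0=(x_2y_1-x_1y_2)s'=q^{-1}e_{12}s'$. So $s'=0$, and then $s=0$. The morphism is therefore an isomorphism.

Let $V_n$ be the simple $U$-module of dimension $n$. We have $V_2\otimes V_n\cong V_{n+1}\oplus V_{n-1}$ for $2\le n<N$. Induction and Krull–Schmidt cancellation give $S\otimes\mathcal E\cong\mathcal E^{\oplus\dim S}$ for every simple $S\in\mathcal C$.

Taking $S=V$ shows that $\mathcal E$ is projective. Moreover, for every simple $S$,
$$\dim\mathrm{Hom}(\mathcal E,S)=\dim\mathrm{Hom}(S^*\otimes\mathcal E,\mathbf 1)=\dim S\cdot\dim\mathrm{Hom}(\mathcal E,\mathbf 1).$$
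So the indecomposable projectives occur in $\mathcal E$ with the multiplicities of a free module. ∎

## 4. From ribbon graphs to the state sum

Fix an H-triangulation with ordered vertices and numbers $z_p$. Orient and frame $L$. Around each vertex $p$ take a small ball $B_p$, identified with a round ball in which $L$ is the upward vertical diameter. Write $\mathcal T$ for all these data.

The sphere $S_p=\partial B_p$ is triangulated by the corner triangles $t\cap S_p$. Orient it so that positive rotation is right-handed about the inward normal.

### 4.1 Attaching bands to the link

Colour $L$ by $V$ outside the balls and by $\mathcal M_p=\mathcal M_{z_p}$ inside $B_p$. At the poles put the inclusion and the projection of the summand $V$.

Let $\xi_p$ be a unit vector field tangent to the circles of latitude of $S_p$. It has index $1$ at each pole. Choose its sign so that it points towards the viewer at the left edge of the ball.

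A *leg* is an $\mathcal A_p$-coloured band that enters $B_p$ with framing vector $\xi_p$. Given legs at distinct heights, continue each one horizontally to the axis. Turn the framing of the axis by an isotopy so that it fits the leg. Attach the leg from the left by the action $\mu:\mathcal A_p\otimes\mathcal M_p\to\mathcal M_p$.

**Lemma 5.** *The value of $\tau$ does not depend on how the axis is turned. It is unchanged when the ends of legs slide over $S_p$ minus the poles, keeping the framing $\xi_p$. Two adjacent parallel legs may be fused by $m$ before they enter.*

*Proof.* Two ways of turning the axis differ by $\theta^k$ below a coupon and $\theta^{-k}$ above it. These cancel by (6).

Sliding is then an isotopy of the graph, except when two legs exchange heights. In that case, bring the two legs next to each other near the axis. The graphs before and after the exchange contain $\mu(1\otimes\mu)$ and $\mu(1\otimes\mu)(\Psi^{\pm1}\otimes1)$. These agree by (5), because $\mu(1\otimes\mu)=\mu(m\otimes1)$. The last identity also proves the statement about fusion. ∎

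Choose a label $g_f\in\mathcal F_f$ for each face $f$. Draw a *tripod* in $f$: a coupon $g_f$ with three bands running to the midpoints of the arcs $f\cap S_p$. Frame it by the normal pointing to the front of $f$.

Just before a band enters $B_p$, rotate its framing to $\xi_p$. A choice of such rotations for all pairs $(p,f)$ is called an *attachment*. Two choices at $(p,f)$ differ by an integer number of turns.

Call the resulting graph $\Gamma(g)$. If every $g_f=1$, the tripods can be erased, so
$$\tau(M,\Gamma(1))=\tau(M,L).\tag{9}$$

Through the maps $\pi_f$, the multilinear function $\Phi(g)=\tau(M,\Gamma(g))$ is a tensor with two indices for each face, one for each adjacent tetrahedron. Grouping indices by tetrahedra, we regard
$$\Phi\in\bigotimes_t\mathrm{Mat}_{N^2}(\mathbb C).$$
Explicitly, a pure tensor $\bigotimes_t S_t$ is the function obtained by inserting $\pi_f(g_f)$ between the two tensors that meet at $f$ and contracting all indices. The matrices of the front faces of $t$ multiply $S_t$ on the left.

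### 4.2 Factorization

**Proposition 6.** *There are a scalar $\kappa$ and translates $\widehat T_t$ of $T^{\epsilon(t)}(0,0)$ such that*
$$\Phi=\kappa\,\nu\bigotimes_t\widehat T_t .$$
*Each $\widehat T_t$ can be chosen using only the data in $t$, including the attachment on its faces. Up to $\doteq$, the scalar $\kappa=\kappa(\mathcal T)$ is independent of the attachment and of these choices.*

*Proof.* Identify $t$, preserving orientation, with the thin tetrahedron in $\mathbb R^3$ with vertices
$$0=(-1,0,h),\quad1=(0,1,-h),\quad2=(1,0,h),\quad3=(0,-1,-h).\tag{10}$$
Here $h$ is small and has sign $\epsilon(t)$. Cut off the corners by planes parallel to the third axis.

The constant field $\eta=(0,0,1)$ points to the front of all four faces and is tangent to the corner triangles. On each corner triangle minus its vertices, choose a homotopy from $\eta$ to $\xi_p$ through non-vanishing tangent fields. At the midpoint of the side $f\cap S_p$, the attachment differs from this homotopy by an integer number $b(t,p,f)$ of right-handed turns.

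Let $\theta_p$ be the twist on the factor $\mathcal A_p$, and put
$$\hat g_f=\prod_{p\in f}\theta_p^{\,b(t,p,f)}(g_f).$$
By (5), $g_f\mapsto\hat g_f$ is the automorphism of $\mathcal F_f$ induced by
$$e_{ij}\mapsto q^{\,b(t,i,f)+b(t,j,f)}e_{ij}.\tag{11}$$

Push the four tripods into $t$ and absorb the extra turns in their coupons. They now have labels $\hat g_f$ and framing $\eta$. The chosen homotopies are applied in thin collars of the corner triangles.

Look at $t$ from the positive third axis. The corners $0,1,2,3$ appear clockwise, and all bands have blackboard framing. A planar isotopy puts the corners on a horizontal line, in this order, with the tripods below. The tripods can be moved to four different depths, with those of the front faces nearest.

Fuse the legs at each corner by Lemma 5. The result is the diagram of a product in $\mathcal B$, since there the bands of a left factor pass over those of a right factor. Put $g'=g_{012}g_{023}$ and $g''=g_{013}g_{123}$. We conclude that $\Phi$ depends on these four labels only through, and linearly on, the element
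$$\hat g'\hat g''\in\mathcal F_t\quad(\epsilon=+),\qquad\qquad \hat g''\hat g'\in\mathcal F_t\quad(\epsilon=-).$$

Suppose $\epsilon=+$; for $\epsilon=-$, exchange single and double primes. The map (11) multiplies $u_f$ and $v_f$ by powers of $\omega$. So there are $h',h''\in\mathcal G\otimes\mathcal G$ with
$$\pi'(\hat g')=h'^{-1}\pi'(g')h',\qquad\pi''(\hat g'')=h''\pi''(g'')h''^{-1}.$$
Put $\widehat T_t=h'T^+(0,0)h''$. By Lemma 3,
$$h'\,\pi'(\hat g'\hat g'')\,T^+(0,0)\,h''=\pi'(g')\,\widehat T_t\,\pi''(g'').\tag{12}$$

The left side is an invertible linear function of $\hat g'\hat g''$. Hence $\Phi$ depends on the four labels only through the right side. This says that $\Phi$ lies in $\mathbb C\widehat T_t\otimes\bigotimes_{t'\ne t}\mathrm{Mat}_{N^2}(\mathbb C)$. The intersection of these subspaces over all $t$ is the line spanned by $\bigotimes_t\widehat T_t$.

Finally, changing the attachment applies powers of the $\theta_p$ to the labels. This replaces $\Phi$ by a translate, so the last assertion follows from (8). ∎

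### 4.3 Charges come from attachments

**Proposition 7.** $\tau(M,L)\doteq\kappa(\mathcal T)\,\langle L\rangle_M$.

*Proof.* Fix a charge $\chi$. Let $\chi_0(t,e)$ be $1/2$ for $e=02,13$ and $0$ for the other edges. As $h\to0$ in (10), the dihedral angles tend to $2\pi\chi_0$.

For $p\in e\subset t$, let $(f,f')$ be the faces of $t$ containing $e$. Order them so that passing from $f$ to $f'$ through $t$ is a positive rotation about the point $e\cap S_p$. Put
$$D(t,p,e)=b(t,p,f')-b(t,p,f).$$

*Step 1: some attachment satisfies $D(t,p,e)\equiv\chi(t,e)-\chi_0(t,e)\pmod N$ everywhere.*

Fix $p$ and consider the medial graph of the triangulation of $S_p$. Its vertices are the faces $f\ni p$, and it has a directed edge $f\to f'$ for each pair $(t,e)$. It cuts $S_p$ into discs with coherently directed boundaries, one inside each triangle and one around each point $e\cap S_p$. View $D$ and $\chi-\chi_0$ as 1-cochains on this graph.

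Around a disc inside a triangle, both cochains sum to zero. For $D$ the sum telescopes, and for $\chi-\chi_0$ it is $1/2-1/2$.

Now consider the disc around $e\cap S_p$. The fields $\eta$ on neighbouring triangles point to the same side of their common arc. So they patch to a non-vanishing field on $S_p$ minus its vertices. Across a corner, this field turns relative to the radial direction by $-\chi_0(t,e)$ full turns, in the limit $h\to0$. Thus at $e\cap S_p$,
$$\operatorname{ind}\eta=1-\sum_t\chi_0(t,e).$$
The index of $\xi_p$ there is $1$ if $e\subset L$, and $0$ otherwise. By the definition of a charge,
$$\operatorname{ind}\xi_p\equiv1-\sum_t\chi(t,e).$$

The number $b(t,p,f)$ is the angle of the attachment minus the angle of the chosen homotopy from $\eta$ to $\xi_p$, measured in turns. In $\sum_tD(t,p,e)$ the attachment angles cancel. What remains is minus the winding number of $\xi_p$ relative to $\eta$. Hence
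$$\sum_tD(t,p,e)=\operatorname{ind}\eta-\operatorname{ind}\xi_p\equiv\sum_t(\chi-\chi_0)(t,e).$$

So $\chi-\chi_0-D$ is a cocycle. Since $H^1(S^2;\mathbb Z_N)=0$, it is the coboundary of a function $s(f)$. Lift $s(f)$ to an integer and add that many turns to the attachment at $(p,f)$. Doing this for every $p$ proves Step 1.

*Step 2: for this attachment, $\widehat T_t\doteq T^{\epsilon(t)}(a,c)$.*

Drop $t$ from the notation and work modulo $N$. At the two ends of an edge $ij$, its two faces are ordered oppositely and the values of $D$ are equal. Therefore
$$b_{ij}=b(i,f)+b(j,f)$$
is the same for both faces $f\supset ij$.

Suppose $\epsilon=+$. In the model (10), the inward normal at vertex $1$ is the second coordinate axis. The ordered pair of faces there is $(123,012)$ for the edge $12$, and $(012,013)$ for the edge $01$. For $\epsilon=-$ both orders are reversed. It follows that
$$
\begin{aligned}
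b_{01}+b_{23}-b_{02}-b_{13}&=[b(1,012)-b(1,123)]+[b(2,123)-b(2,012)]=2\epsilon c,\\
b_{03}+b_{12}-b_{02}-b_{13}&=[b(1,012)-b(1,013)]+[b(0,013)-b(0,012)]=-2\epsilon a.
\end{aligned}
$$

Now apply (11). The first three pairs in (7) satisfy $\hat g''=\hat g'$, because $b_{ij}$ does not depend on the face. The identity $v_{013}=u_{012}v_{023}+v_{012}$ becomes
$$\hat v_{013}=q^{-2\epsilon c}\hat u_{012}\hat v_{023}+q^{2\epsilon a}\hat v_{012}
=\omega^{\epsilon c}\hat u_{012}\hat v_{023}+\omega^{-\epsilon a}\hat v_{012}.$$
So $\hat g''=\hat g'$ for all four pairs in (7).

By (12), $\widehat T_t$ therefore satisfies the four equations of Lemma 3. These determine it up to a scalar, since it is invertible and the $\pi''(g'')$ generate the full matrix algebra. Thus $\widehat T_t$ and $T^\epsilon(a,c)$ are proportional translates of $T^\epsilon(0,0)$, and (8) proves Step 2.

Evaluating Proposition 6 at $g=1$ and using (9) finishes the proof. ∎

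## 5. The constant is one

Let $\Sigma$ be a triangulated torus with $n$ vertices. It has $2n$ faces, and $n\ge 7$.

A *piece* is a compact triangulated 3-manifold with an oriented framed tangle in its 1-skeleton, such that:

- the boundary is a non-empty full subcomplex;
- the tangle contains every vertex;
- the tangle meets the boundary exactly in its endpoints.

Let $P_1,P_2$ be pieces bounded by $\Sigma$, and let $P_1',P'_2$ be pieces bounded by $-\Sigma$. Assume that the orientations and framings of the tangles match along $\Sigma$.

Choose one order and one injective function $z$ on the union of all their vertices. Choose the balls $B_p$ piece by piece, so that $\Sigma$ cuts $B_p$ along its equatorial disc when $p\in\Sigma$. This gives data $\mathcal T_{ij}$ on the four closed manifolds $P_i\cup P'_j$.

**Proposition 8.** $\kappa(\mathcal T_{11})\,\kappa(\mathcal T_{22})\doteq\kappa(\mathcal T_{12})\,\kappa(\mathcal T_{21})$.

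*Proof.* Choose the attachments and the tensors $\widehat T_t$ once for each piece, with a common attachment on $\Sigma$. Let $\kappa_{ij}$ and $\nu_{ij}$ be the resulting scalars in Proposition 6. The definition of $\nu$ gives $\nu_{11}\nu_{22}=\nu_{12}\nu_{21}$.

For each face of $\Sigma$, use two parallel tripods, one pushed to each side. By Lemma 5 they act as a single tripod labelled by the product, with the front label on the left. The graph now meets $\Sigma$ only at its $n$ vertices, in strands coloured $\mathcal M_p$. Each half has a $V$-edge.

Put $d=N^{2n}$. Contracting the tensors and labels in $P_i$ gives a vector in $\mathbb C^d$, with one index for each face of $\Sigma$. Contracting those in $P'_j$ gives a covector. By Proposition 6, $\tau$ is $\kappa_{ij}\nu_{ij}$ times their pairing.

Every standard basis vector arises in this way. Indeed, choose a non-zero entry of each $\widehat T_t$. Label the faces by matrix units that select these entries and produce the required boundary indices. Then rescale one label. The same applies to covectors.

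For these graphs, the matrix in (D) is
$$\big(\zeta_{ij}\kappa_{ij}\nu_{ij}\big)_{i,j=1,2}\otimes I_d .$$

At least two marked points have the same sign, and they have different values of $z$. Duals of free $H$-modules are free, and so are tensor products of free modules with arbitrary modules. By Lemma 4, the module $\mathcal L\otimes W_1\otimes\dots\otimes W_n$ in (D) is therefore free. Its dimension is $N^4N^{2n}$, so the state space has dimension $N^{2n}=d$.

The displayed matrix thus has rank at most $d$. Its $2\times2$ factor must have determinant zero, which is the assertion. ∎

**Lemma 9.** *Let $P$ be a compact 3-manifold with non-empty triangulated boundary. Suppose it contains an oriented framed tangle whose endpoints are exactly the boundary vertices. After an isotopy of the tangle relative to the boundary, $P$ can be triangulated as a piece with the given boundary triangulation.*

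*Proof.* Extend the triangulation over $P$ with the tangle as a subcomplex. Subdivide relative to the boundary, so that the boundary becomes full. The interior vertices then span a connected subcomplex, and some of them lie on the tangle.

Suppose some vertex is not on the tangle. Then there is an edge $pp^*$ between interior vertices, with $p$ on the tangle and $p^*$ off it. Let $p_0$ be a neighbour of $p$ along the tangle. In the 2-sphere linking $p$, choose a simple edge path $p_0,p_1,\dots,p_k=p^*$ that avoids the other neighbour of $p$ along the tangle.

Stellarly subdivide the edges $pp_0,\dots,pp_{k-1}$ at new vertices $p'_0,\dots,p'_{k-1}$. The cone from $p$ on the path $p_0'\cdots p'_{k-1}p^*$ is a disc that meets the tangle only in the edge $p_0'p$. Push that edge across the disc.

The tangle now contains $p^*$, all the new vertices, and all the vertices it contained before. The boundary is unchanged and still full. Repeat until no vertex is missed. ∎

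### Proof of the Theorem

We prove (3).

A $V$-coloured meridian around a $V$-coloured strand acts by $\sum_{j=0}^{N-1}q^{N(N-1-2j)}=N$. Hence $\tau(S^3,C_m)\doteq N^{m-1}$. By (A), (B) and Proposition 7,
$$\kappa(\mathcal T)\doteq1\quad\text{for all data }\mathcal T\text{ on }(S^3,C_m).\tag{13}$$

Let $L$ have $m$ components. Then $(M,L)$ is obtained from $(S^3,C_m)$ by integral surgery on a link disjoint from $C_m$. This follows from the Lickorish–Wallace theorem and the fact that crossing changes are realized by $\pm1$-surgeries. Let $O_1,\dots,O_k$ be the solid tori removed, and let $O'_1,\dots,O'_k$ be those glued in.

Triangulate each torus $\Sigma_s=\partial O_s$ with an even number of vertices. Take an arc $I_s\subset\Sigma_s$ containing all the vertices in its interior, and the rectangle $I_s\times[-1,1]$ in a bicollar. In this rectangle draw a simple closed curve $\gamma_s$ that zigzags across $\Sigma_s$ exactly at the vertices.

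Band-sum $C_m$ with each $\gamma_s$, using bands outside the solid tori that avoid the interiors of the discs bounded by the $\gamma_s$. This changes the link only by an isotopy in the complement of the surgery link. The link now crosses each $\Sigma_s$ exactly at its vertices. Both $O_s$ and $O_s'$ contain the inner half of $\gamma_s$ in a collar.

The meridians of $O_s$ and $O_s'$ have intersection number $\pm1$. Let $O''_s$ be a solid torus on the outer side of $\Sigma_s$ whose meridian is their sum. Put the outer half of $\gamma_s$ in its collar. Then both $O_s''\cup O_s$ and $O_s''\cup O_s'$ are $S^3$, and in both $\gamma_s$ is an unknot.

By Lemma 9, triangulate the exterior of the surgery link and all the $O_s,O_s',O_s''$ as pieces. Choose the remaining data once for all pieces. Let $\mathcal T_s$ be the resulting data on the manifold obtained by the first $s$ surgeries.

Apply Proposition 8 along $\Sigma_s$. Take $P_1$ to be the part common to $\mathcal T_{s-1}$ and $\mathcal T_s$, and take $P_2=O_s''$, $P_1'=O_s$, $P_2'=O_s'$. This gives
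$$\kappa(\mathcal T_{s-1})\,\kappa(O_s''\cup O_s')\doteq\kappa(\mathcal T_s)\,\kappa(O_s''\cup O_s).$$
By (13), the two unknot factors and $\kappa(\mathcal T_0)$ are all $\doteq1$. By induction, $\kappa(\mathcal T_k)\doteq1$.

The triangulation underlying $\mathcal T_k$ is an H-triangulation of $(M,L)$. Proposition 7 gives (3) for it, and (A) gives (3) for every H-triangulation. ∎

### Proof of the Corollary

Present $M\#M'$ by a split union of surgery links. By the Theorem, adding $M'$ multiplies the invariant by the Hennings evaluation and the Gauss sum of its surgery link, normalized as in (1).

Chen, Kuppum and Srinivasan [CKS, Theorem 1.1] proved that the Hennings invariant of $M'$ for $U$ equals $|H_1(M')|\,\tau^{SO(3)}(M')$ if $b_1(M')=0$, and is zero otherwise. By Lemma 1, when $b_1(M')=0$ the normalization in (1) is
$$(\mathfrak g\Delta_+^U)^\ell\doteq(\mathfrak g\Delta^U_+)^{\sigma_+}(\bar{\mathfrak g}\Delta^U_-)^{\sigma_-}.$$
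This proves the connected sum formula.

Since $|G(M)|^2=|H^1(M;\mathbb Z_N)|$, every rational homology sphere satisfies
$$|\langle O\rangle_M|=|H_1(M)|\;|H^1(M;\mathbb Z_N)|^{1/2}\;|\tau^{SO(3)}(M)|.$$
The first two factors are bounded above and below independently of $N$.

For $\omega=e^{4\pi i/N}$ we have $q=e^{-2\pi i/N}$. At this root, the limit $\frac{4\pi}N\log|\tau^{SO(3)}(M)|\to\mathrm{Vol}(M)$ for closed hyperbolic fillings of the figure-eight knot is proved by Ohtsuki [Oh] for integral slopes and by Wong and Yang [WY] in general. ∎
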